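# Large-degree asymptotics of the Gromov–Witten invariants of projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a complete large-degree asymptotic expansion for the primary Gromov–Witten invariants of $\mathbb P^N$, for every $N\ge3$ and every genus. It holds along every ray on which all types of incidence condition have positive density. The leading term depends on the genus through intersection numbers on $\overline{\mathcal M}_{g,n}$. As a consequence we prove Zinger's conjecture on the growth of curve counts in $\mathbb P^3$.

## 1. Introduction

Let $h_a\in H^{2a}(\mathbb P^N)$ be the class of a linear subspace of codimension $a$. For $d\ge1$ and $k=(k_2,\dots,k_N)$ put
$$n_g(d,k)=\frac{\langle h_2^{\otimes k_2},\dots,h_N^{\otimes k_N}\rangle_{g,d}}{k_2!\cdots k_N!}.$$
We always impose the dimension constraint
$$\sum_{a=2}^N(a-1)k_a=(N+1)d+(N-3)(1-g).\tag{1}$$

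### Previous results

For $N=2$, Di Francesco and Itzykson [DI] predicted that $n_g\sim C_g\,b^d d^{(5g-7)/2}$. Tian and Wei [TW] proved this for $g\le1$, building on [DI] and on notes of Zinger. Guo, Tian and Xu [GTX] proved it for all $g$ in August 2026, with a full expansion and an explicit leading constant. They leave $\mathbb P^3$ for future work.

For $N\ge3$, the best results I know of are exponential upper bounds ([Z, §2.2]; see also [M]) and logarithmic asymptotics for rational curves through points in $\mathbb P^3$ [BM]. Two problems have been open since 2016.

* Zinger [Z, Conjecture 2.4] conjectured that the normalized counts of rational curves in $\mathbb P^3$ have a nonzero exponential growth rate along rays. He notes that even a lower bound is elusive, because the WDVV recursion has negative coefficients.
* Tian and Wei [TW, (1.4)] predicted, for general targets, a full asymptotic expansion along rays.

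### New results

From now on $N\ge3$. Let
$$\Sigma=\Big\{\kappa\in\mathbb R_{>0}^{N-1}:\ \sum_{a=2}^N(a-1)\kappa_a=N+1\Big\},\qquad 
a_g=\frac{\langle\tau_0^3\tau_2^{3g}\rangle_g}{8\,(3g)!\;\Gamma\big(\frac{5g+1}2\big)}>0,$$
where $\langle\tau_{l_1}\cdots\tau_{l_n}\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\psi_1^{l_1}\cdots\psi_n^{l_n}$. Thus $a_0=\frac1{8\sqrt\pi}$, $a_1=\frac1{48}$ and $a_2=\frac7{1080\sqrt\pi}$.

**Theorem 1.** *There are real-analytic functions $\rho:\Sigma\to\mathbb R_{>0}^{N-1}$ and $A,B:\Sigma\to\mathbb R_{>0}$ such that, for all $g\ge0$ and $J\ge1$,*
$$n_g(d,k)=a_g\,A(\kappa)B(\kappa)^{g-1}\,\rho(\kappa)^{-k}\,d^{\frac{5g-5-N}2}\Big(1+\sum_{j=1}^{J-1}c_{g,j}(\kappa,r)\,d^{-j/2}+O(d^{-J/2})\Big)$$
*as $d\to\infty$. Here $\rho^{-k}=\prod_a\rho_a^{-k_a}$. The estimate is uniform for $\kappa$ in a compact subset of $\Sigma$ and $r=k-d\kappa$ in a bounded set. The $c_{g,j}$ are analytic in $\kappa$ and polynomial in $r$, and $c_{0,j}=0$ for odd $j$.*

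This is the expansion predicted by Tian and Wei, for all interior rays. In positive genus one must allow half-integer powers, as in their own theorem for $\mathbb P^2$. In particular, along these rays the invariants are eventually positive, and their growth rate does not depend on the genus.

**Corollary 2 (Zinger's conjecture).** *Let $N_{g,d}(p)$ be the genus $g$, degree $d$ invariant of $\mathbb P^3$ with $2d-p$ point conditions and $2p$ line conditions. For positive integers $\alpha,\beta$ with $\beta\le2\alpha$, the limit*
$$\lim_{d\to\infty}\left(\frac{N_{0,\alpha d}(\beta d)}{((2\alpha+\beta)d)!}\right)^{1/d}$$
*exists and is nonzero. If $\beta<2\alpha$, the same limit is obtained in every genus.*

The condition $\beta\le 2\alpha$ only says that the number of points is nonnegative. Apart from the case $\beta=2\alpha$, we make no claim about rays in the boundary of $\Sigma$.

The proof also gives the following.

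**Theorem 3.** *Let $M\subset H^*(\mathbb P^N,\mathbb C)$ be any connected open neighbourhood of $0$ to which the big quantum product extends holomorphically, together with the Hessian of the genus-zero potential. Then multiplication by the Euler field has $N+1$ distinct eigenvalues at every point of $M$.*

### Method

The guiding idea is Norbury's [N]. He studied stationary descendant invariants of $\mathbb P^N$ with a fixed number of insertions. He reduced them to genus zero using the dimension bound on $\overline{\mathcal M}_{g,n}$, and found that the leading large-degree term is that of a *point*, up to rescaling. We apply this principle when the number of insertions grows with the degree. We implement it through the Givental–Teleman formula (§7), as [GTX] do for $\mathbb P^2$.

The main difficulty is the genus-zero input. For $\mathbb P^2$ it is a single ordinary differential equation with a positive recursion. For $N\ge 3$ it is a system of partial differential equations with mixed signs. We treat it in three steps.

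1. Mutations of exceptional bundles rule out collisions of eigenvalues (§3).
2. Perron–Frobenius theory and convexity show that the positive boundary of the domain of convergence is a fold of the map from canonical to flat coordinates (§§4–5).
3. The other relevant boundary points are non-characteristic, hence regular (§6).

Perron–Frobenius theory was used in small quantum cohomology in [R, GGI]. For $\mathbb P^2$, the degeneration of the coordinate change was studied by Guzzetti [Gu], and our flow in §5 plays the role of the time change in [TW]. The continuation argument in §6 is of the type introduced by Zerner [Ze].

## 2. The Frobenius structure

Let $V=H^*(\mathbb P^N,\mathbb C)$, with pairing $\eta(h_a,h_b)=\delta_{a+b,N}$. Write $t=\sum t_ah_a$, $\mathbf t=(t_2,\dots,t_N)$ and $\partial_a=\partial/\partial t_a$. Put
$$P_{g,d}(\mathbf t)=\sum_kn_g(d,k)\,\mathbf t^k,\qquad \Phi^{g}=\sum_{d\ge1}e^{dt_1}P_{g,d}(\mathbf t),\qquad \Phi=\Phi^0,\qquad F=\frac16\int_{\mathbb P^N} t^3+\Phi .$$
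Subscripts on $F$ and $\Phi$ denote partial derivatives. So $F_{ab}=t_{N-a-b}+\Phi_{ab}$, where $t_c=0$ for $c<0$.

We use the following standard facts [FP, I].

* The numbers $n_0(d,k)$ are nonnegative, and $F$ converges near $0$.
* The product defined by $\eta(h_a\star h_b,h_c)=F_{abc}$ is associative, with unit $h_0$.
* At $\mathbf t=0$ the algebra is $\mathbb C[h_1]/(h_1^{N+1}-e^{t_1})$, with $h_a=h_1^a$.

By the last fact,
$$F_{N,N-1}\text{ contains the monomial }e^{t_1}t_2,\qquad F_{N-1,N-1}\text{ contains the monomial }e^{t_1}t_3.\tag{2}$$

Let $\Omega\subset\mathbb C^{N-1}$ be the interior of the set where $\sum_{d,k}n_0(d,k)\mathbf t^k$ converges absolutely. It is a complete Reinhardt domain. By (1), $F$ is holomorphic on the contractible domain
$$\mathcal D=\{t\in V:\ (e^{(a-1)t_1/(N+1)}t_a)_{a\ge2}\in\Omega\}.$$

The Euler field is $E=(N+1)\partial_1+\sum_a(1-a)t_a\partial_a$. By (1), $E\Phi=(3-N)\Phi$. Differentiating twice gives, with $h_{N+1}=0$,
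$$E\star h_a=(N+1)h_{a+1}+\sum_{b=0}^N(1+a-b)F_{a,N-b}\,h_b.\tag{3}$$
So a covector $\nu$, with components $\nu_a=\nu(h_a)$, is an eigencovector of $E\star$ with eigenvalue $u$ exactly when, for all $a$,
$$u\nu_a=(N+1)\nu_{a+1}+\sum_{b=0}^N(1+a-b)F_{a,N-b}\,\nu_b.\tag{$\mathrm R_a$}$$

Let $\mathcal S$ be the space of $\eta$-self-adjoint endomorphisms of $V$. Define $G(t)\in\mathcal S$ by $\eta(Gh_a,h_b)=F_{ab}$. Let $\mu h_a=(a-N/2)h_a$; this operator is skew-adjoint. For $X\in\mathcal S$ put
$$U(X)=(N+1)(h_1\cup{})+X+[X,\mu]\in\mathcal S,\qquad \operatorname{pr}X=Xh_0 .$$
Then $\operatorname{pr}G(t)=t$ and $dG(v)=v\star$. By (3), $U(G(t))=E\star$.

Let $\mathcal S^\circ\subset\mathcal S$ be the open set where $U$ has distinct eigenvalues $u_0,\dots,u_N$. Locally on $\mathcal S^\circ$ choose $\eta$-orthonormal eigenvectors $f_i$, with spectral projections $\Pi_i\in\mathcal S$. Put
$$\sigma_i=\eta(f_i,h_0),\qquad \gamma_{ij}=\gamma_{ji}=\frac{\eta(f_i,\mu f_j)}{u_j-u_i}\quad(i\ne j).$$
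Let $D_i$ be the vector field $X\mapsto\Pi_i(X)$. The next lemma is a form of Dubrovin's isomonodromy equations [D].

**Lemma 4.** *The fields $D_i$ commute, and*
$$D_ju_i=\delta_{ij},\qquad D_i\operatorname{pr}=\sigma_if_i,\qquad D_j\sigma_i=\gamma_{ij}\sigma_j\ \ (j\ne i),\qquad D_i\sigma_i=-\sum_{j\ne i}\gamma_{ij}\sigma_j.\tag{4}$$
*So they define a foliation of $\mathcal S^\circ$, with local coordinates $u_i$ on the leaves.*

*If $G$ is holomorphic near $t$ and $G(t)\in\mathcal S^\circ$, then $G$ is a local isomorphism onto a leaf, with inverse $\operatorname{pr}$. In that case every $\sigma_i$ is nonzero, and the characters of $(V,\star)$ are $du_i=\eta(f_i,\cdot)/\sigma_i$.*

*Proof.* We have $D_jU=\Pi_j+[\Pi_j,\mu]$. First-order perturbation theory gives $D_ju_i=\delta_{ij}$, and $D_jf_i=\gamma_{ij}f_j$ for $j\neq i$. Hence $D_j\Pi_i=D_i\Pi_j$, so the fields commute. The field $\sum_jD_j$ shifts $U$ by a scalar, so it annihilates $f_i$. This proves (4).

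The operators $v\star$ form an $(N+1)$-dimensional space commuting with $U$. They therefore span the same space as the $\Pi_i$. So $G$ is a local isomorphism onto a leaf, and $v\star=\sum_i du_i(v)\Pi_i$. Applying this to $h_0$ gives $v=\sum_i du_i(v)\sigma_if_i$, which proves the rest. ∎

Put $\zeta=e^{2\pi\mathrm i/(N+1)}$. At $\mathbf t=0$ we label the eigenvalues so that
$$u_j=t_0+(N+1)\zeta^je^{t_1/(N+1)},\qquad \partial_au_j=\zeta^{ja}e^{at_1/(N+1)}.\tag{5}$$

## 3. The eigenvalues never collide

Let $M$ be as in Theorem 3 and let $M^\circ=\{t\in M: G(t)\in\mathcal S^\circ\}$. By (5), $M^\circ$ is the complement of a proper analytic subset, so it is connected. We quote three results.

**(a)** (Bondal [B]; see also [P, §1].) Let $\mathfrak O$ be the orbit of the exceptional collection $(\mathcal O,\dots,\mathcal O(N))$ under mutations. Every collection in $\mathfrak O$ consists of exceptional vector bundles. A left mutation replaces an adjacent pair $(\mathcal A,\mathcal B)$ by $(\mathcal L,\mathcal A)$. A right mutation replaces it by $(\mathcal B,\mathcal R)$. These bundles are given by exact sequences
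$$0\to\mathcal L\to\operatorname{Hom}(\mathcal A,\mathcal B)\otimes\mathcal A\to\mathcal B\to0,\qquad 0\to\mathcal A\to\operatorname{Hom}(\mathcal A,\mathcal B)^*\otimes\mathcal B\to\mathcal R\to0 .$$

**(b)** (Dubrovin [D, Lecture 4]; see also [GGI, §§2, 4].) The connection $d+z^{-1}dG+(\mu-z^{-1}U)\,dz/z$ on $M\times\mathbb C^*$ is flat. Its flat sections carry a bilinear pairing preserved by parallel transport.

Suppose $t\in M^\circ$, $\phi\in\mathbb R$, and the numbers $\operatorname{Im}(e^{-\mathrm i\phi}u_j)$ are distinct. Then there is a distinguished basis of flat sections, asymptotic to $e^{-u_j/z}f_j$ in a sector of angle greater than $\pi$ centred on $\arg z=\phi$. It is ordered by these numbers, unique up to signs, and locally constant in $(t,\phi)$.

When a single $\arg(u_i-u_j)-\phi$ crosses $\pi\mathbb Z$, the basis changes by a mutation. Whether the mutation is left or right depends only on whether this angle increases or decreases.

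**(c)** ([GGI, §5].) At $t=0$ there is an isometry from the flat sections to $K(\mathbb P^N)\otimes\mathbb C$, with the Euler form, that takes the distinguished basis, up to signs, to the classes of a collection in $\mathfrak O$.

**Lemma 5.** *A nonempty sequence of left mutations never takes a collection in $\mathfrak O$ to one with the same K-classes up to signs.*

*Proof.* Write $\mathcal A\preceq\mathcal B$ if $\mathcal A$ embeds in $\mathcal B^{\oplus m}$ for some $m$. This relation is transitive. It is also antisymmetric on exceptional bundles. Indeed, if $\mathcal A\preceq\mathcal B\preceq\mathcal A$, some composite $\mathcal A\to\mathcal B\to\mathcal A$ is nonzero, hence invertible. Since $\mathcal B$ is indecomposable, $\mathcal A\cong\mathcal B$.

By (a), $\mathcal L\preceq\mathcal A\preceq\mathcal B$ for each adjacent pair, and $\mathcal A\not\cong\mathcal B$. So a left mutation makes a collection strictly smaller in the componentwise order.

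Suppose a nonempty sequence of left mutations preserves the classes up to signs. Ranks are positive, so it preserves them exactly. Iterating it produces infinitely many pairwise non-isomorphic exceptional bundles. They have finitely many Hilbert polynomials. Each is $\preceq$ a member of the initial collection, so their maximal slopes are bounded above. They therefore form a bounded family [HL, Theorem 3.3.7].

In a flat family over a scheme of finite type, the fibres isomorphic to a given bundle $\mathcal A$ with $\operatorname{Ext}^1(\mathcal A,\mathcal A)=0$ form an open set. A Noetherian space cannot contain infinitely many disjoint nonempty open sets. This is a contradiction. ∎

*Proof of Theorem 3.* By (b), (c) and the connectedness of $M^\circ$, statement (c) holds at every pair $(t,\phi)$ allowed in (b).

Suppose $p\in M\setminus M^\circ$. Take a ball in $M$ around $p$, and a complex line through $p$ that meets $M^\circ$ inside the ball. After a ramified change of parameter on the line, the eigenvalues are holomorphic functions of a parameter $s$ vanishing at $p$. So
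$$u_i-u_j=c_{ij}s^{m_{ij}}(1+O(s)),\qquad c_{ij}\ne0,$$
with integers $m_{ij}\ge0$ that are not all zero. Choose $\phi$ with $\operatorname{Im}(e^{-\mathrm i\phi}c_{ij})\neq0$ whenever $m_{ij}=0$.

Let $s$ run counterclockwise around a small circle. Pairs with $m_{ij}=0$ produce no crossings. For every other pair, $\arg(u_i-u_j)$ has positive derivative and increases by $2\pi m_{ij}$. These properties survive a $C^1$-small perturbation of the loop. The $u_i$ are local coordinates on $M^\circ$, so we may assume that crossings happen one at a time.

By (b), the basis undergoes a nonempty sequence of mutations, all of the same type. Reversing the loop if necessary, we may assume they are left mutations. The loop lies in a ball on which the connection is holomorphic, so the flat sections have no monodromy along it. The basis therefore returns to itself up to signs. This contradicts Lemma 5. ∎

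Since $\mathcal D$ is simply connected, the $u_j$ are now holomorphic functions on all of $\mathcal D$, labelled by (5).

**Lemma 6.** *The domain $\Omega$ is bounded.*

*Proof.* Otherwise the complete Reinhardt domain $\Omega$ contains a whole coordinate axis, say the $t_m$-axis. On this axis, with $t_0=t_1=0$, the $u_j$ are entire and pairwise distinct. For $j\ge 2$ the ratio $(u_j-u_0)/(u_1-u_0)$ omits $0$ and $1$, so it is constant by Picard's theorem.

Hence $u_j=\alpha(t_m)+\beta(t_m)\zeta^j$ for some functions $\alpha,\beta$. By (5), $\zeta^{jm}=\alpha'(0)+\beta'(0)\zeta^j$ for all $j$. This is impossible for $2\le m\le N$, by linear independence of characters. ∎

For $x=(x_2,\dots,x_N)\in\mathbb R^{N-1}$ define
$$L(x)=\limsup_{d\to\infty}\frac1d\log P_{0,d}(e^{x}),\qquad w=(1,2,\dots,N-1).$$
By (1), $L(x+cw)=L(x)+(N+1)c$. It follows that, when $t_2\cdots t_N\neq0$,
$$t\in\mathcal D\iff\operatorname{Re}t_1+L(\log|\mathbf t|)<0.\tag{6}$$
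Since $\Omega$ is a bounded neighbourhood of $0$, $L$ is finite. Since $n_0\ge0$, it is convex and nondecreasing in each variable. Moreover,
$$\text{if }L\text{ is affine on a line }x+\mathbb R\xi,\text{ then }\xi\in\mathbb Rw.\tag{7}$$
To see this, add multiples of $w$ to $\xi$ and $x$ so that $L$ is a negative constant on the line. The exponential of the line then lies in the bounded set $\Omega$, so the modified $\xi$ is zero.

## 4. A priori bounds

Let $\mathcal D^+$ be the set of real $t\in\mathcal D$ with $t_2,\dots,t_N>0$. It is convex in the coordinates $(t_0,t_1,\log\mathbf t)$. Write $\chi=du_0$ and $\chi_a=\partial_au_0$, so that $\chi_0=1$.

**Lemma 7.** *On $\mathcal D^+$ we have $\chi_a>0$, $\chi_1\ge e^{t_1/(N+1)}$ and $u_0>t_0$. With a suitable sign of $f_0$, we also have, for $j\ne0$,*
$$u_0-\operatorname{Re}u_j\ge(N+1)\Big(1-\cos\frac{2\pi}{N+1}\Big)e^{t_1/(N+1)},\qquad|\sigma_j|\ge\sigma_0>0.\tag{8}$$

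*Proof.* Consider real $t\in\mathcal D$ with $t_2,\dots,t_N\ge0$. The matrices of the operators $h_a\star$ are nonnegative. The matrix of $h_1\star$ dominates its value at $\mathbf t=0$. So it is irreducible, with spectral radius at least $e^{t_1/(N+1)}$.

Its Perron eigenvalue is simple. Hence its positive eigencovector, normalized to be $1$ on $h_0$, is a character of $(V,\star)$. This character is $du_0$ at $t=0$, and therefore everywhere by continuity.

An eigenvalue of a nonnegative matrix that has a positive eigencovector is the spectral radius. Applied to $h_a\star$, this gives $|\partial_au_j|\le\chi_a$. So $u_0$ and $u_0-\operatorname{Re}u_j$ are nondecreasing in $t_2,\dots,t_N$, and (5) gives their lower bounds.

Finally, $\eta(f_j,f_j)=1$ gives $\sigma_j^{-2}=\sum_a\partial_au_j\,\partial_{N-a}u_j$. This yields the last inequality. ∎

**Lemma 8.** *Let $t\in\mathcal D^+$, with $(t_1,\mathbf t)$ confined to a compact subset of $\mathbb R\times\mathbb R_{>0}^{N-1}$. Then all $\Phi_{ab}$ are bounded, and $\max_b\chi_b\le C\min(\chi_1,\chi_{N-1},\chi_N)$ for a constant $C$.*

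*Proof.* Neither $\Phi$ nor $\chi$ depends on $t_0$, so take $t_0=0$. Write $\lesssim$ for inequalities up to a uniform constant. Equation $(\mathrm R_0)$ reads
$$0<u_0=(N+1)\chi_1-\sum_{b\ge2}(b-1)t_b\chi_b .$$
Together with $\chi_1\gtrsim1$, this gives $\chi_b\lesssim\chi_1$ for all $b$.

Let $\Theta=\sum_{a\ge2}(a-1)^2t_a\partial_a$, and let $E^2$ be the square of the derivation $E$. Then
$$E\star E=E\cup E+\sum_b\big((E^2-\Theta)\Phi_{N-b}\big)\,h_b .$$
Consider a monomial of $\Phi_{N-b}$ of degree $d$ in $e^{t_1}$. By (1), $E$ multiplies it by $2-b$, and $\Theta$ multiplies it by at least $(N+1)d+b-2\ge d$. So $E^2-\Theta$ multiplies it by at most $N^2-d$. This is at most $-d/2$ for all but finitely many monomials.

Applying the character $\chi$ gives
$$0\le u_0^2=\chi(E\star E)\le C\chi_1-\frac12\sum_b\Phi_{1,N-b}\,\chi_b .$$
Hence
$$\sum_b\Phi_{1,N-b}\,\chi_b\lesssim\chi_1.\tag{9}$$
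By (9) and $(\mathrm R_1)$, $u_0\chi_1\lesssim\chi_1$. So $u_0$ is bounded.

Every term on the right of $(\mathrm R_{N-1})$ and $(\mathrm R_N)$ is nonnegative. Keeping the terms with $b=1$ and using (2), we get
$$u_0\chi_{N-1}\ge e^{t_1}t_3\,\chi_1,\qquad u_0\chi_N\ge e^{t_1}t_2\,\chi_1 .$$
Thus $\chi_{N-1},\chi_N\gtrsim\chi_1$. The term $b=N-1$ of (9) now gives $\Phi_{11}\lesssim1$. By (1), $k_a\le2Nd$ in genus zero, so $\Phi_{ab}\lesssim\Phi_{11}$ term by term. ∎

## 5. The positive boundary is a fold

Put $\varphi(\mathbf t)=-L(\log\mathbf t)$. A *positive boundary point* is a point $p=(0,\varphi(\mathbf p),\mathbf p)$ with $\mathbf p\in\mathbb R^{N-1}_{>0}$. By Lemma 8 and monotone convergence, the series for $G$ converges at $p$. Put $X_*=G(p)$.

**Proposition 9.** *We have $X_*\in\mathcal S^\circ$. Let $\Lambda$ be a small neighbourhood of $X_*$ in its leaf, and regard the $t_a$ as functions on $\Lambda$ through $\operatorname{pr}$. Put $T=-D_0\sigma_0$ and $\nu=\eta(f_0,\cdot)$.*

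1. *At $X_*$ we have $\nu_0=\sigma_0=0$, $\sigma_j\ne0$ for $j\neq0$, $T>0$, and $\nu_1,\dots,\nu_N>0$.*
2. *The function $L$ is real-analytic, and $\frac{\partial L}{\partial x_a}(\log\mathbf p)=p_a\nu_a/\nu_1$, with $\nu$ evaluated at $X_*$.*
3. *There are holomorphic coordinates $(y,t_0,\mathbf t)$ on $\Lambda$ with*
$$t_1=\varphi(\mathbf t)-y^2,\qquad\sigma_0=\sqrt{2T\nu_1}\;y+O(y^2).$$
*For $t\in\mathcal D^+$ near $p$, $G(t)$ is the point of $\Lambda$ with coordinates $\big(\sqrt{\varphi(\mathbf t)-t_1},\,t_0,\mathbf t\big)$.*

*Proof.* **Step 1: $X_*\in\mathcal S^\circ$.** By dominated convergence, $G$ is continuous on
$$K=\{t\text{ real}:\ t_1\le p_1,\ 0<t_a\le p_a\text{ for }a\ge2\}.$$
Points of $K$ with $t_1<p_1$ lie in $\mathcal D^+$.

By (8), the eigenvalue $u_0$ of $U(X_*)$ with largest real part is simple. So $D_0$ extends to an analytic, nonvanishing vector field near $X_*$. Let $X(s)$ and $X^\varepsilon(s)$ be the trajectories of $-D_0$ starting at $X_*$ and at $G(p-\varepsilon h_1)$. For small $\varepsilon>0$ they exist, and stay near $X_*$, on a common interval $[0,s_0]$.

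As long as $t^\varepsilon=\operatorname{pr}X^\varepsilon$ stays in $\mathcal D^+$, we have $X^\varepsilon=G(t^\varepsilon)$, and $t^\varepsilon$ has velocity
$$-\sigma_0f_0=-\sigma_0^2\sum_a\chi_{N-a}h_a .$$
All coordinates decrease. So $t^\varepsilon$ stays in $K\cap\{t_1\le p_1-\varepsilon\}\subset\mathcal D^+$ on all of $[0,s_0]$. By Lemma 8, each coordinate decreases at most $C$ times as fast as $t_1$.

Letting $\varepsilon\to0$ gives $X(s)=G(t(s))$, where $t(s)\in K$ and
$$0\le p_a-t_a(s)\le C\,(p_1-t_1(s))\qquad(0\le a\le N).$$
For small $s>0$ we have $X(s)\ne X_*$. Hence $t_1(s)<p_1$ and $t(s)\in\mathcal D^+$. By Theorem 3 and (4), the eigenvalues $u_1,\dots,u_N$ are distinct and constant along this trajectory. Therefore $X_*\in\mathcal S^\circ$.

Along the trajectory $\nu_a=\sigma_0\chi_a$. Since $\nu\ne0$ at $X_*$, Lemma 8 shows that at $X_*$ all $\nu_a\ge0$ and $\nu_1,\nu_{N-1},\nu_N>0$.

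**Step 2: exactly one $\sigma_i$ vanishes.** We first observe:

$(*)$ *If $X\in\Lambda$ is a limit of points of $\Lambda\cap G(\mathcal D^+)$ and all $\sigma_i(X)\ne0$, then $\operatorname{pr}X\in\mathcal D^+$ and $X=G(\operatorname{pr}X)$.*

Indeed, by (4), $\operatorname{pr}|_\Lambda$ has a holomorphic local inverse on a neighbourhood $O$ of $\operatorname{pr}X$. By convexity we may take $O\cap\mathcal D^+$ connected. The inverse agrees with $G$ on an open part of $O\cap\mathcal D^+$, hence on all of it. So $\Phi_{11}$, a power series in $e^{t_1}$ with nonnegative coefficients, continues analytically to $\operatorname{pr}X$. By Pringsheim's theorem, $e^{t_1}$ is not its radius of convergence. Now (6) gives $(*)$.

Since $p\notin\mathcal D^+$, some $\sigma_i$ vanishes at $X_*$. By (8), $\sigma_0$ does. Thus $\sigma_0(X(s))\sim c's^m$ for some $c'>0$ and some integer $m\ge1$.

Suppose $\sigma_j(X_*)=0$ for some $j\ne0$. Then $D_0\sigma_j=\gamma_{0j}\sigma_0$ gives $\sigma_j(X(s))=O(s^{m+1})$. This contradicts (8).

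We also have $d\sigma_0\ne0$ on $\Lambda$ at $X_*$. The $h_0$-component of $f_0$ is $\nu_N>0$, so $\mu f_0\neq0$. Since $\eta(f_0,\mu f_0)=0$, some $\gamma_{0j}$ is nonzero. Then $D_j\sigma_0=\gamma_{0j}\sigma_j\ne0$.

**Step 3: $T>0$.** The foliation is invariant under complex conjugation. So the real points of $\Lambda$ form a real form of $\Lambda$, on which $f_0$, $\sigma_0$ and $D_0$ are real. Let $W$ be a small open half-ball $\{\sigma_0>0\}$ at $X_*$ in this real form.

The set $W\cap G(\mathcal D^+)$ contains $X(s)$ for small $s>0$. It is open in $W$ by Lemma 4 and closed in $W$ by $(*)$. Hence $W\subset G(\mathcal D^+)$.

Let $\kappa$ be a subgradient of $L$ at $\log\mathbf p$. Its entries are nonnegative. Put
$$\ell(t)=t_1-p_1+\sum_{a\ge2}\kappa_a\log(t_a/p_a),\qquad\lambda=\ell\circ\operatorname{pr}.$$
Then $\lambda(X_*)=0$, and $\lambda\le0$ on $\overline W$ by (6). By (4),
$$D_0\lambda=\sigma_0\,d\ell(f_0),\qquad\text{where }d\ell(f_0)\ge\nu_{N-1}>0\text{ at }X_*.\tag{10}$$

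Since $X_*$ maximizes $\lambda$ on $\overline W$, we have $d\lambda=-c\,d\sigma_0$ at $X_*$ for some $c\ge0$. If $c>0$, then $\lambda\le-\frac c2\sigma_0$ on $W$ near $X_*$, because $\lambda\le0$ on $\{\sigma_0=0\}$. But (10) gives $\lambda(X(s))=O(s^{m+1})$, while $\sigma_0(X(s))\sim c's^m$. So $c=0$.

Thus $X_*$ is a critical point of $\lambda$. The Hessian $\mathcal H$ of $\lambda$ there is negative semidefinite, because $\lambda\le0$ on a half-ball. By (10) and Step 2,
$$\mathcal H(D_0,\cdot)=d\ell(f_0)\,d\sigma_0\ne0 .$$
An isotropic vector of a semidefinite form lies in its kernel. Hence $\mathcal H(D_0,D_0)<0$, which means $T>0$.

**Step 4: the normal form.** On $\{\sigma_0=0\}$ the differential of $\operatorname{pr}$ has kernel $\mathbb CD_0$ and image $\ker\nu$. Since $T\nu_1\neq0$, the functions $(\sigma_0,t_0,\mathbf t)$ are coordinates on $\Lambda$. In these coordinates $D_0=-T\,\partial/\partial\sigma_0$ along $\{\sigma_0=0\}$.

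By (4), $\nu(d\operatorname{pr})=\sigma_0\,du_0$. Evaluating on $\partial/\partial\sigma_0$ gives
$$\nu_1\frac{\partial t_1}{\partial\sigma_0}=-\frac{\sigma_0}T+O(\sigma_0^2).$$
Hence $t_1=\tilde\varphi(t_0,\mathbf t)-y^2$, with $\tilde\varphi$ and $y=\sigma_0/\sqrt{2T\nu_1}+O(\sigma_0^2)$ holomorphic.

Real points with $y>0$ lie in $W$, so they project into $\mathcal D^+$. As $y\to0$ we have $\chi_1=\nu_1/\sigma_0\to\infty$, so real points with $y=0$ do not project into $\mathcal D$. By (6), $\tilde\varphi=\varphi$. This proves part 3 and the analyticity of $L$. Restricting $\nu(d\operatorname{pr})=\sigma_0\,du_0$ to $y=0$ gives $\nu_1\,d\varphi+\sum_{a\ge2}\nu_a\,dt_a=0$, which proves part 2.

Finally, suppose $\nu_a(X_*)=0$ for some $a\ge2$. Then $\partial L/\partial x_a$ vanishes at $\log \mathbf p$. By convexity and monotonicity, $L$ is constant on a half-line parallel to the $x_a$-axis. Since $L$ is analytic everywhere, it is constant on the whole line. This contradicts (7), because $N\ge3$. ∎

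## 6. There are no other singularities

By homogeneity it is enough to consider boundary points with $t_2>0$.

**Proposition 10.** *Let $p$ be a positive boundary point. Let $\theta_1,\dots,\theta_N\in\mathbb R$, not all in $2\pi\mathbb Z$, with $\theta_2=0$. Then $G$ extends holomorphically to the union of $\mathcal D$ and a neighbourhood of*
$$p'=(0,\ p_1+\mathrm i\theta_1,\ p_2e^{\mathrm i\theta_2},\dots,p_Ne^{\mathrm i\theta_N}).$$

*Proof.* By Proposition 9 and monotone convergence, the sum of the series $\Phi_{11}$ is continuous on $\overline{\mathcal D^+}$ near $p$. By Dini's theorem the series converges uniformly there. It dominates every $\Phi_{ab}$ up to a constant, so $G$ is continuous on $\overline{\mathcal D}$ near $p'$.

Let $\nu$ denote its value at $X_*$. By Proposition 9(2), the defining function in (6) has differential $\operatorname{Re}\nu'/\nu_1$ at $p'$, where
$$\nu'_0=0,\qquad\nu'_1=\nu_1,\qquad\nu'_a=\nu_ae^{-\mathrm i\theta_a}\quad(a\ge2).$$

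*Claim: $\nu'$ is not an eigencovector of $U(G(p'))$.*

Suppose it is, with eigenvalue $u'$, and put $v'=u'-F_{1,N-1}(p')$. Equations $(\mathrm R_{N-1})$ and $(\mathrm R_1)$ become
$$v'\nu'_{N-1}=(N+1)\nu'_N+\sum_{b=1}^{N-2}(N-b)F_{N-1,N-b}(p')\,\nu'_b,\tag{11}$$
$$(N+1)\nu'_2=v'\nu'_1+\sum_{b=3}^N(b-2)F_{1,N-b}(p')\,\nu'_b.\tag{12}$$
The same equations hold at $p$, for $\nu$ and $v=u_0-F_{1,N-1}(p)$.

Every derivative of $F$ in these two sums is a series in $e^{t_1},t_2,\dots,t_N$ with nonnegative coefficients. So (11) gives $|v'|\le v$. Each term on the right of (12), expanded into monomials, is therefore bounded in modulus by its positive counterpart at $p$. The left sides at $p$ and $p'$ are equal, since $\theta_2=0$. So each term equals its counterpart.

In particular $v'=v$. The monomial $t_{b-1}$ of $F_{1,N-b}$ gives $\theta_{b-1}\equiv\theta_b\pmod{2\pi}$ for $3\le b\le N$. So $\theta_2,\dots,\theta_N\in2\pi\mathbb Z$. Now the left sides of (11) at $p$ and $p'$ are equal too, and the monomial $e^{t_1}t_3$ from (2) gives $\theta_1\in2\pi\mathbb Z$. This contradiction proves the claim.

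Use the affine coordinates $z=\nu'(t-p')/\nu_1$ and $\xi=(t_a-p'_a)_{a\ne1}$. Then $\partial_z=h_1$, and the $\partial_{\xi_a}$ span $\ker\nu'$. Every third derivative of $F$ other than $\partial_z^3F$ is a linear combination of entries of the $\partial_{\xi_a}G$.

By the claim there is $e\in\ker\nu'$ with $\nu'(Ue)\neq0$ at $p'$. Associativity gives
$$d^3F(Ue,h_1,h_1)=d^3F(e,Uh_1,h_1).$$
The coefficient of $\partial_z^3F$ in this identity is $\nu'(Ue)/\nu_1$, so we can solve for $\partial_z^3F$. Thus, on $\mathcal D$ near $p'$,
$$\partial_zG=\sum_{a\neq1}M_a(G)\,\partial_{\xi_a}G,\tag{13}$$
with $\operatorname{End}(\mathcal S)$-valued functions $M_a$ that are holomorphic near $G(p')$.

By the Cauchy–Kovalevskaya theorem there are $\delta,c>0$ with the following property. Any holomorphic data on $\{z=0,\ |\xi|<1\}$ that stay within $\delta$ of $G(p')$ extend to a solution of (13) on $\{|z|<c,\ |\xi|<c\}$.

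The system (13) is invariant under translations and under simultaneous dilation of $z$ and $\xi$. For small $\varepsilon>0$, the slice $\{z=-c\varepsilon/2,\ |\xi|<\varepsilon\}$ lies in $\mathcal D$, because the defining function equals $-c\varepsilon/2+O(\varepsilon^2)$ on it. By continuity, $G$ is within $\delta$ of $G(p')$ on this slice. We obtain a solution on
$$\{|z+c\varepsilon/2|<c\varepsilon,\ |\xi|<c\varepsilon\},$$
which is a neighbourhood of $p'$.

By uniqueness, the solution agrees with $G$ near the slice. For fixed $\xi$, the neighbourhood meets $\mathcal D$ in a convex set. So they agree on the whole intersection. ∎

## 7. The leading pole is that of a point

Define $R(z)=1+R_1z+\cdots$ by $[R_{n+1},U]=(n+\mu)R_n$. On $\mathcal S^\circ$ this recursion has a unique solution. In the basis $f_i$, its entries are polynomials in the $\eta(f_i,\mu f_j)$ and the $(u_i-u_j)^{-1}$. So the $R_n$ are holomorphic on $\mathcal S^\circ$. Also $\eta(f_i,R_1f_j)=\gamma_{ij}$ for $i\ne j$. Put
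$$\sum_{j\ge2}T_{i,j}z^j=z\,\eta\big(f_i,\ h_0-R(z)^{-1}h_0\big).$$
On $\{\sigma_0=0\}$, equation (4) gives $T_{0,2}=\sum_{j\ne0}\gamma_{0j}\sigma_j=T$.

We use the Givental–Teleman formula [Gi, Te], in the form given in [PPZ, §§2–3]. As a formal series at $t=0$, and up to a constant coming from degree zero, $\partial_1^3\Phi^g$ is a finite sum over stable graphs of genus $g$ with three legs. Each vertex has a colour $i\in\{0,\dots,N\}$. Each half-edge, including each leg, has an exponent $l\ge0$. A graph contributes $|\mathrm{Aut}|^{-1}$ times the product of the following factors, evaluated at $G(t)$.

* Each edge gives a polynomial in the entries of the $R_n$.
* Each leg of exponent $l$ at a vertex of colour $i$ gives $[z^l]\,\eta(f_i,R(z)^{-1}h_1)$.
* Each vertex of genus $g'$ and colour $i$, with exponents $l_1,\dots,l_n$, gives
$$\sum_{m\ge0}\frac{\sigma_i^{\,2-2g'-n-m}}{m!}\sum_{j_1,\dots,j_m\ge2}T_{i,j_1}\cdots T_{i,j_m}\,\langle\tau_{l_1}\cdots\tau_{l_n}\tau_{j_1}\cdots\tau_{j_m}\rangle_{g'}.\tag{14}$$

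The graph sum does not depend on the order or the signs of the $f_i$. It is a holomorphic function on $\{X\in\mathcal S^\circ:\prod_i\sigma_i\ne0\}$.

**Proposition 11.** *For every $g\geq 0$, the series $\partial_1^3\Phi^g$ converges on $\mathcal D$. It extends holomorphically across each point $p'$ of Proposition 10. Near a positive boundary point,*
$$\partial_1^3\Phi^g=y^{-(5g+1)}\,\Psi_g(y,\mathbf t),\qquad y=\sqrt{\varphi(\mathbf t)-t_1},$$
*where $\Psi_g$ is holomorphic and*
$$\Psi_g(0,\mathbf t)=\Gamma\Big(\frac{5g+1}2\Big)\,a_g\,b(\mathbf t)^{g-1},\qquad b=T^{1/2}(2\nu_1)^{-5/2}\big|_{y=0}.$$

*Proof.* By Theorem 3 and Lemma 4, the graph sum composed with $G$ is holomorphic on $\mathcal D$ and near each $p'$. A holomorphic function on the complete Reinhardt domain $\Omega$ is the sum of its Taylor series. With the homogeneity (1), this proves the first two statements.

On $\Lambda$, the only singular factors are the negative powers of $\sigma_0$ in (14). The dimension of $\overline{\mathcal M}_{g',n+m}$ forces
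$$m\le3g'-3+n-\sum l_s .$$
So a vertex has a pole of order at most $5g'-5+2n$, a number that is positive for every stable vertex. For a graph with $e$ edges, these bounds add up to
$$5(g-1-e)+2(2e+3)=5g+1-e .$$
The order $5g+1$ is reached only by the graph with no edges, with colour $0$, all $l_s=0$, $m=3g$ and all $j_s=2$. Its leading part is
$$\frac{\langle\tau_0^3\tau_2^{3g}\rangle_g}{(3g)!}\;\nu_1^3\,T^{3g}\,\sigma_0^{-(5g+1)} .$$
Substituting $\sigma_0=\sqrt{2T\nu_1}\,y+O(y^2)$ gives the result. ∎

## 8. Proof of Theorem 1

**Extracting the degree.** Fix a positive boundary point $p$, and regard $\partial_1^3\Phi^g=\sum_d d^3P_{g,d}(\mathbf t)\,q^d$ as a function of $q=e^{t_1}$. By Proposition 11 and compactness, there is $\varepsilon>0$ with the following property. For $\mathbf t$ in a small complex neighbourhood of $\mathbf p$, this function is holomorphic on the disc $|q|<e^{p_1+\varepsilon}$ slit along $e^{\varphi(\mathbf t)}[1,\infty)$.

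Deform Cauchy's integral to a larger circle together with a Hankel contour around the slit [FS, Chapter VI]. The circle contributes an exponentially smaller term. A term $(\varphi-t_1)^{-\alpha}$ contributes $e^{-d\varphi}d^{\alpha-1}/\Gamma(\alpha)$. Writing $\Psi_g=\sum_j\Psi_{g,j}(\mathbf t)y^j$, we obtain
$$P_{g,d}(e^x)=e^{dL(x)}\,d^{\frac{5g-7}2}\left(\sum_{j<J}\frac{\Psi_{g,j}(e^x)}{\Gamma\big(\frac{5g+1-j}2\big)}\,d^{-j/2}+O(d^{-J/2})\right).\tag{15}$$
This holds uniformly for $x$ in a complex neighbourhood of $\log\mathbf p$, with $L$ continued analytically. The leading coefficient is $a_g\,b(e^x)^{g-1}$. For $g=0$ the terms with odd $j$ vanish, because $\Gamma$ has poles there.

**Nondegeneracy.** We claim that $Q=(\partial^2L/\partial x_a\partial x_b)_{3\le a,b\le N}$ is positive definite at every real $x$. It is semidefinite by convexity.

Suppose $\xi$ is real, with $\xi_2=0$ and $Q(\xi,\xi)=0$. Put
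$$\phi(z)=L(x+z\xi)-L(x)-z\,\xi\cdot\nabla L(x)=O(z^3).$$
For large $d$, choose $k$ at random with probability $n_0(d,k)e^{k\cdot x}/P_{0,d}(e^x)$. Let $Z_d=\xi\cdot(k-d\,\nabla L(x))$. By (15),
$$\mathbb E\,e^{zZ_d}=e^{d\phi(z)}\beta_d(z),$$
where the holomorphic functions $\beta_d$ converge uniformly near $0$ to a nonvanishing function.

Hence $\mathbb EZ_d^2=\beta_d''(0)$ is bounded. So on a fixed small imaginary interval, $\mathbb Ee^{zZ_d}$ has bounded derivative and modulus at least $1/2$. Its logarithmic derivative $d\,\phi'(z)+\beta_d'/\beta_d$ is therefore bounded there as $d\to\infty$. This forces $\phi\equiv0$.

By analyticity, $L$ is affine on the whole line $x+\mathbb R\xi$. By (7) and $\xi_2=0$, we get $\xi=0$. This proves the claim.

**The saddle point.** Let $\kappa\in\Sigma$. By Lemma 6, all coordinates are bounded above on $\{L\le0\}$. So $\kappa\cdot x$ attains its maximum on this set, at a point $x(\kappa)$ with $L=0$. There $\nabla L$ is proportional to $\kappa$. Since $w\cdot\nabla L=N+1=w\cdot\kappa$, we have $\nabla L=\kappa$.

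The Hessian of $L$ has kernel exactly $\mathbb Rw$, which is transverse to $\{L=0\}$. So $x(\kappa)$ is unique and depends analytically on $\kappa$. Define
$$\rho(\kappa)=e^{x(\kappa)},\qquad A(\kappa)=(2\pi)^{1-N/2}\big(\det Q(x(\kappa))\big)^{-1/2},\qquad B(\kappa)=b(\rho(\kappa)).$$

**Extracting $k$.** By (1), $k_2$ is determined by $d,k_3,\dots,k_N$. With $\theta=(0,\theta_3,\dots,\theta_N)$, Fourier inversion gives
$$n_g(d,k)\,\rho^k=\frac1{(2\pi)^{N-2}}\int_{[-\pi,\pi]^{N-2}}P_{g,d}(\rho\,e^{\mathrm i\theta})\,e^{-\mathrm ik\cdot\theta}\,d\theta .$$

Suppose $\theta$ lies outside a fixed small neighbourhood of $0$. By Propositions 10 and 11, $\sum_d d^3P_{g,d}(\rho e^{\mathrm i\theta})q^d$ is holomorphic on a neighbourhood of the closed unit disc. By compactness, the integrand is exponentially small, uniformly in such $\theta$.

Near $\theta=0$, insert (15) and $k=d\kappa+r$. Each term is a power of $d$ times the integral of an analytic amplitude against
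$$e^{-\mathrm ir\cdot\theta}\exp\Big(d\big[L(x(\kappa)+\mathrm i\theta)-\mathrm i\kappa\cdot\theta\big]\Big)=e^{-\mathrm ir\cdot\theta}\exp\Big(d\big[-\tfrac12Q(\theta,\theta)+O(|\theta|^3)\big]\Big).$$
The modulus of this expression is at most $e^{-cd|\theta|^2}$ for some $c>0$. This controls the remainder in (15).

By Laplace's method, each integral is $d^{1-N/2}$ times an asymptotic series in $1/d$. Its coefficients are analytic in $\kappa$ and polynomial in $r$. The overall leading term is
$$a_g\,A(\kappa)B(\kappa)^{g-1}\,d^{\frac{5g-7}2+1-\frac N2}.$$
All estimates are locally uniform in $\kappa$ and $r$. This proves Theorem 1. ∎

## 9. Proof of Corollary 2

Let $N=3$, so that (1) does not involve $g$.

Suppose first that $\beta<2\alpha$. Apply Theorem 1 in degree $\alpha d$, with $k=(2\beta d,(2\alpha-\beta)d)$ and $\kappa=(2\beta/\alpha,\,2-\beta/\alpha)$. By Stirling's formula, the limit in every genus is
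$$\left(\frac{2\beta}{(2\alpha+\beta)\,\rho_2(\kappa)}\right)^{2\beta}\left(\frac{2\alpha-\beta}{(2\alpha+\beta)\,\rho_3(\kappa)}\right)^{2\alpha-\beta}>0 .$$

Now let $\beta=2\alpha$. Put $m_d=n_0(d,(4d,0))$ and $r_a=\sup_\Omega|t_a|\in(0,\infty)$. It suffices to prove that $m_d^{1/d}\to r_2^{-4}$. The series $\sum m_dt_2^{4d}$ converges for $|t_2|<r_2$, so $\limsup m_d^{1/d}\le r_2^{-4}$.

Let $I_j$ be the number of rational curves of degree $d$ through $j$ points and $4d-2j$ lines, and take $j<2d$. The space $\overline M_{0,4d-j}(\mathbb P^3,d)$ is an irreducible projective variety, and the classes $H_i=\mathrm{ev}_i^*h_1$ are nef. Write $I_j=\int H_1^2H_2^2\,Y$, where $Y$ is the monomial in the other $H_i$ given by the remaining conditions. The Khovanskii–Teissier inequality [La, §1.6] and the divisor equation give
$$I_j^2\ge\Big(\int H_1^3H_2\,Y\Big)\Big(\int H_1H_2^3\,Y\Big)=(d\,I_{j+1})^2 .$$
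Hence $I_0\ge d^jI_j$, and
$$m_d\ge\frac{d^j\,j!\,(4d-2j)!}{(4d)!}\;n_0\big(d,(4d-2j,j)\big)\ge\Big(\frac j{16ed}\Big)^jn_0\big(d,(4d-2j,j)\big).$$

Take $j=\lfloor\varepsilon d\rfloor$ and apply Theorem 1 with $\kappa=(4-2\varepsilon,\varepsilon)$. Since $\rho_a(\kappa)\le r_a$,
$$\liminf_{d\to\infty}m_d^{1/d}\ge\Big(\frac\varepsilon{16e}\Big)^\varepsilon r_2^{-4+2\varepsilon}\,r_3^{-\varepsilon}.$$
Letting $\varepsilon\to0$ completes the proof. ∎
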